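\documentclass[11pt,a4paper]{article}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\J}{\mathcal J}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sol}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathfrak M}
\newcommand{\TO}{\mathsf T}
\newcommand{\jj}{\mathbf j}
\newcommand{\psym}{p_{\rm sym}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
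\DeclareMathOperator{\im}{Im}

\title{Spontaneous symmetry breaking and long-range order\\
for coupled Sachdev--Ye--Kitaev models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two Sachdev--Ye--Kitaev models with a common disorder and a
quartic coupling of strength $\alpha\notin[0,1]$ break their flavor
symmetry spontaneously at all sufficiently low positive temperatures. The
broken group is $\mathbb Z_2$ for Majorana fermions and $U(1)$ for complex
fermions. Both effects were predicted, for this range of $\alpha$, by Kim,
Klebanov, Tarnopolsky and Zhao and by Klebanov, Milekhin, Tarnopolsky and
Zhao from the appearance of a complex scaling dimension. Starting from the
finite-dimensional Hamiltonians, we obtain long-range order of the
off-diagonal Green function in the quenched Gibbs state, a free energy
strictly below that of the symmetric solution, and a phase transition.
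The proof combines a cavity recursion for mixtures of phases, a monotone
comparison with a determinant interaction, and a logarithmic estimate for
the linearized Schwinger--Dyson equation.
\end{abstract}

\section{Introduction and main results}

We establish spontaneous symmetry breaking for two coupled
Sachdev--Ye--Kitaev (SYK) models. At inverse temperature $\beta$, their
symmetric Green function is comparable to $\tau^{-1/2}$ over a range of
times of logarithmic length $\log\beta$, and the linearized equation
acquires an unstable mode once this range is long enough. We deform the
interaction, keeping the symmetric solution fixed, until this mode crosses
zero. The sign of the linear response next to the crossing is incompatible
with convexity of the pressure, which excludes the symmetric solution from
equilibrium.

The SYK model \cite{SY93,Kit15,MS16} describes $N$ fermions with Gaussian
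quartic couplings. Kim, Klebanov, Tarnopolsky and Zhao \cite{KKTZ19} coupled
two Majorana copies and found a range of couplings in which a fermion
bilinear has scaling dimension $\frac12+\ii f$, $f\ne0$. This is the
counterpart of a supercritical inverse-square potential \cite{KLSS09}.
They predicted that a $\mathbb Z_2$ symmetry is then spontaneously broken at
low temperature. Klebanov, Milekhin, Tarnopolsky and Zhao \cite{KMTZ20}
predicted the breaking of a $U(1)$ symmetry for two complex copies; see
also \cite{SLPF20}. The evidence in these works consists of a formal
large-$N$ expansion, numerical solutions of the Schwinger--Dyson equations
and exact diagonalization. Benedetti \cite{Ben21} derived, within conformal
field theory, the instability of a conformal solution having such a
dimension.

The rigorous thermodynamics of a single SYK model is recent. Quenched and
annealed free energies were compared in \cite{ACKK25}, building on
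\cite{HO22}. Gamarnik, Pernice, Schmidhuber and Zlokapa \cite{GPSZ26}
obtained the limiting free energy at high temperature. He \cite{He26}
identified it at every temperature in terms of the unique solution of the
scalar Schwinger--Dyson equation. A large-$N$ Wick theorem of Schmidhuber
and Zlokapa for the same model is used in \cite[Appendix~D]{MLD26}. To our
knowledge, neither symmetry breaking nor a phase transition has been proved
for the coupled models. Two further difficulties arise for them. The
equations have several solutions, so correlations need not factorize.
Moreover, the equilibrium solution is a saddle point of the action even at
high temperature, so an additional unstable direction does not by itself
show that a solution is absent from equilibrium.

\paragraph{The models and their order parameters.}
Let $\chi_a^j$, $a\in\{1,2\}$, $1\le j\le N$, be Majorana operators with
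$\{\chi_a^i,\chi_b^j\}=\delta_{ab}\delta_{ij}$. For $\alpha\in\R$, the
\emph{Majorana model} of \cite{KKTZ19} is
\begin{equation}\label{eq:HM}
 H_N=\frac1{4!}\sum_{i,j,k,l}J_{ijkl}
 \bigl(\chi_1^i\chi_1^j\chi_1^k\chi_1^l+\chi_2^i\chi_2^j\chi_2^k\chi_2^l
 +6\alpha\,\chi_1^i\chi_1^j\chi_2^k\chi_2^l\bigr).
\end{equation}
The tensor $J$ is antisymmetric, and its entries with $i<j<k<l$ are
independent centered Gaussians of variance $6/N^3$. With fermionic
annihilation operators $c_{aj}$, the \emph{complex model} of
\cite{KMTZ20} is
\begin{equation}\label{eq:HC}
 H_N=\sum_{i,j,k,l}J_{ij,kl}
 \bigl(c_{1i}^*c_{1j}^*c_{1k}c_{1l}+c_{2i}^*c_{2j}^*c_{2k}c_{2l}
 +8\alpha\,c_{1i}^*c_{2j}^*c_{2k}c_{1l}\bigr).
\end{equation}
Here we adopt the convention that the four indices are distinct. The
couplings are circular complex Gaussians of variance $(2N)^{-3}$,
independent apart from
$J_{ij,kl}=-J_{ji,kl}=-J_{ij,lk}=\overline{J_{kl,ij}}$. Set
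\[
\begin{array}{llll}
 m=2,&\quad\J^2=1+3\alpha^2,&\quad\kappa=6\alpha(\alpha-1)/\J^2
   &\quad\text{for \eqref{eq:HM}},\\[2pt]
 m=4,&\quad\J^2=1+8\alpha^2,&\quad\kappa=8\alpha(\alpha-1)/\J^2
   &\quad\text{for \eqref{eq:HC}}.
\end{array}
\]
The complex dimension satisfies $f\tanh(\pi f/2)=\kappa/2$. It is present
exactly when $\kappa>0$, that is, when $\alpha\notin[0,1]$.

Write $Z_N=\Tr e^{-\beta H_N}$ and
$\langle X\rangle=Z_N^{-1}\Tr(e^{-\beta H_N}X)$. In the two models,
respectively, put
\[
 O_N(t)=\frac1N\sum_je^{\ii tH_N}\chi_1^je^{-\ii tH_N}\chi_2^j,\qquad
 O_N(t)=\frac1N\sum_je^{\ii tH_N}c_{1j}e^{-\ii tH_N}c_{2j}^* .
\]
The symmetry $\chi_2\mapsto-\chi_2$ of \eqref{eq:HM} reverses the sign of
$O_N(t)$. The axial symmetry
$(c_1,c_2)\mapsto(e^{\ii\phi}c_1,e^{-\ii\phi}c_2)$ of \eqref{eq:HC}
multiplies it by $e^{2\ii\phi}$. Thus $\langle O_N(t)\rangle=0$ for every
realization of the disorder, and symmetry breaking is detected by
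long-range order.

\begin{thmA}[Spontaneous breaking of $\mathbb Z_2$ and $U(1)$]
There is an absolute constant $C_0$ with the following property. In either
model, let $\alpha\notin[0,1]$ and
$\beta\ge\beta_0:=\J^{-1}\exp(C_0/\sqrt\kappa)$. Then, for every $t_0>0$,
\begin{equation}\label{eq:LRO}
 \liminf_{N\to\infty}\int_0^{t_0}
 \E\bigl\langle O_N(t)^*O_N(t)\bigr\rangle\,dt>0 .
\end{equation}
\end{thmA}

\paragraph{The free energy.}
Let $\omega_n=(2n+1)\pi/\beta$ for $n\ge0$. For functions even about
$\beta/2$, put $\wh u_n=\int_0^\beta u(\tau)\sin(\omega_n\tau)\,d\tau$. The
symmetric Green function is the unique solution of
\begin{equation}\label{eq:scalar}
 \frac1{\wh g_n}=\omega_n+\J^2\,\wh{(g^3)}_n,\qquad
 g(\tau)=\int\frac{\cosh E(\beta/2-\tau)}{2\cosh(\beta E/2)}\,d\rho(E),
\end{equation}
with $\rho$ an even probability measure; see \cite[Section~2]{He26} or
Proposition~\ref{prop:rigid}. Its pressure is that of $m$ single-flavor
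models with coupling $\J$:
\[
 \psym(\beta)=m\Bigl(\frac{\log2}2-\sum_{n\ge0}\log(\omega_n\wh g_n)
 -\frac{3\beta\J^2}8\int_0^\beta g^4\,d\tau\Bigr).
\]

\begin{thmB}[Phase transition]
In either model, $N^{-1}\log Z_N$ converges in $L^2$ to a constant
$p(\beta)$ for every $\beta>0$. If $\alpha\notin[0,1]$, the following hold.
\begin{enumerate}
\item For small $\beta$, one has $p(\beta)=\psym(\beta)$ and
$\E\langle O_N(t)^*O_N(t)\rangle\to0$ for every $t$.
\item For every $\beta\ge\beta_0$, one has $p(\beta)>\psym(\beta)$.
\item The function $p$ is not real analytic on $(0,\infty)$.
\end{enumerate}
\end{thmB}

\paragraph{The instability criterion.}
Both theorems follow from a spectral condition on the symmetric solution.
Define the ladder operator $K_\beta$ on $\ell^2(\mathbb N_0)$ by
\begin{equation}\label{eq:K}
 (K_\beta)_{nl}=\frac{2\J^2}\beta\,\wh g_n\wh g_l
 \int_0^\beta g^2\cos(\omega_n\tau)\cos(\omega_l\tau)\,d\tau .
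\end{equation}

\begin{thmC}[Linear instability implies symmetry breaking]
In either model, the following hold.
\begin{enumerate}
\item If $\kappa\|K_\beta\|>1$, then $p(\beta)>\psym(\beta)$ and
\eqref{eq:LRO} holds for every $t_0>0$.
\item There are absolute constants $c,C>0$ such that
$\|K_\beta\|\ge c\log^2(\beta\J)$ whenever $\beta\J\ge C$.
\end{enumerate}
\end{thmC}

\begin{remark}[Scope]
The proof shows that the off-diagonal Green function is not identically
zero in any phase of the Gibbs state. The papers \cite{KKTZ19,KMTZ20} make
further predictions that we do not prove: nonvanishing at the single time
$t=0$, a gap, the order of the transition, and absence of order for
$\alpha\in[0,1]$. The breaking of the additional antiunitary symmetry of
\eqref{eq:HM} is obtained for part of the range in Remark~\ref{rem:anti}.
\end{remark}

\paragraph{Organization of the paper.}
Section~\ref{sec:laws} decomposes limiting correlations into phases.
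Section~\ref{sec:cavity} shows that each phase solves the Schwinger--Dyson
equation and has action equal to the pressure. Section~\ref{sec:det}
introduces the comparison interaction, and Section~\ref{sec:crossing}
studies the eigenvalue crossing. Theorems~A--C are proved in
Section~\ref{sec:proofs}. Appendix~\ref{app:local} contains a locality
estimate.

\section{Limit laws for the collective Green function}\label{sec:laws}

\paragraph{Notation.}
In Sections~\ref{sec:laws} and~\ref{sec:cavity}, each site $j$ carries an
even number $m$ of Majorana operators $\chi_a^j$. An \emph{interaction} is a
finite family of real tensors $T\in(\R^m)^{\otimes4}$. Given also a real
antisymmetric matrix $\varepsilon$ and $\mu\in\R$, let
\begin{equation}\label{eq:H}
 H_N=\eta_N\sum_{T,\jj}\xi_{T,\jj}\,h_{T,\jj}
 +\frac{\ii\mu}2\sum_{j}\varepsilon_{ab}\chi_a^j\chi_b^j,\qquad
 h_{T,\jj}=T_{abcd}\,\chi_a^{j_1}\chi_b^{j_2}\chi_c^{j_3}\chi_d^{j_4}.
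\end{equation}
Repeated flavor indices are summed, $\jj$ runs over ordered quadruples of
distinct sites, the $\xi_{T,\jj}$ are independent standard Gaussians, and
$\eta_N^2=1/(4N^3)$. We write $X(z)=e^{zH_N}Xe^{-zH_N}$, denote fermionic
time ordering by $\TO$, and use the annealed state
\[
 \Omega_N(X)=\E\Tr(e^{-\beta H_N}X)/\E Z_N .
\]
For an $m\times m$ matrix $G$, the covariance polynomial and self-energy are
\[
 V(G)=\sum_T\langle T,G^{\otimes4}T\rangle,\qquad
 \Sigma(G)_{ab}=\frac14\frac{\partial V}{\partial G_{ab}} .
\]

Let $\B$ be the real Banach space of continuous Hermitian matrix functions
on $[0,\beta]$ with $G(\beta-\tau)=G(\tau)^\top$. We extend them by
$G(-\tau)=-G(\tau)^\top$ for $\tau>0$. Real and imaginary parts are taken
entrywise. Thus $\re G$ is symmetric and even about $\beta/2$, whereas
$\im G$ is antisymmetric and odd. For odd functions put
$\wh u_n=\int_0^\beta u\cos(\omega_n\tau)\,d\tau$. Functions of equal parity
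satisfy $\sum_{n\ge0}\wh u_n\wh v_n=\frac\beta2\int_0^\beta uv$. The
coefficients of $G\in\B$ are the real matrices
\[
 \wh G_n=-\ii\int_0^\beta e^{\ii\omega_n\tau}G(\tau)\,d\tau
 =\wh{(\re G)}_n+\wh{(\im G)}_n .
\]

A function in $\B$, of any matrix size, is a \emph{Lehmann function} if
$G(\tau)=\int e^{-\tau E}d\nu(E)$ for a positive semidefinite matrix measure
$\nu$. It extends continuously to $0\le\re z\le\beta$ and holomorphically
to the interior. With $d\rho=(1+e^{-\beta E})\,d\nu$, one has
$\wh G_n=\int(\omega_n+\ii E)^{-1}d\rho$, so the symmetric part of $\wh G_n$
is nonnegative. Tensor products and real compressions preserve the Lehmann
property. In particular $\Sigma(G)$ is Lehmann if $G$ is.

Let $\LL$ be the set of $m\times m$ Lehmann functions with
$G(0)+G(\beta)=I$, that is, $\rho(\R)=I$. They satisfy $0<G(\tau)\le I$.
Taking vague limits of the measures $\rho$ shows that $\LL$ is closed in $\B$.

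\subsection{Concentration and locality}

\begin{lemma}\label{lem:conc}
As $N\to\infty$, $\log Z_N-\log\E Z_N\to0$ in $L^2$. If $X_N$ are uniformly
bounded random operators, then $\E\langle X_N\rangle-\Omega_N(X_N)\to0$.
\end{lemma}
\begin{proof}
In any state of $n$ Majorana fermions, the squared expectations of all
monomials of degree four have sum at most $Cn^2$; see \cite{HO22} and
\cite[Theorem~II.1]{ACKK25}. Hence
$|\nabla_\xi\log Z_N|^2=\beta^2\eta_N^2\sum\langle h_{T,\jj}\rangle^2\le C/N$.
Gaussian concentration gives
$\E\exp(\lambda(\log Z_N-\E\log Z_N))\le e^{C\lambda^2/N}$. This proves the
first assertion and shows that $Z_N/\E Z_N\to1$ in $L^2$, which implies the
second.
\end{proof}

For a fixed list of sites and flavors, set
\[
 W_N(z)=\Omega_N\bigl(\chi_{a_1}^{j_1}(z_1)\cdots\chi_{a_q}^{j_q}(z_q)\bigr),
 \qquad
 \mathcal T_q=\{\beta\ge\re z_1\ge\dots\ge\re z_q\ge0\}.
\]
The function $W_N$ is entire, and H\"older's inequality for Schatten norms
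gives $|W_N|\le1$ on $\mathcal T_q$. In the next two statements the tensors
may depend on $N$ within a bounded set.

\begin{lemma}[Locality]\label{lem:local}
The functions $W_N$ are locally uniformly bounded on a complex neighborhood
of $\mathcal T_q$ independent of $N$. Suppose $j_r\ne j_{r+1}$, and let
$\widetilde W_N$ be obtained by exchanging the factors in positions $r$ and
$r+1$, together with their arguments. Then $W_N+\widetilde W_N\to0$ on
$(\ii\R)^q$.
\end{lemma}
The proof is given in Appendix~\ref{app:local}.

\subsection{Decomposition into phases}

The following result plays the role of the decomposition of mean-field
equilibrium states into product states \cite{FSV80}.

\begin{proposition}\label{prop:law}
Every sequence $N\to\infty$ has a subsequence for which there is a
probability measure $\pi$ on $\LL$ with the following property. If each site
in the list occurs exactly twice, then
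\begin{equation}\label{eq:law}
 W_N(z)\longrightarrow\pm\int\prod_{r<r',\ j_r=j_{r'}}
 G_{a_ra_{r'}}(z_r-z_{r'})\,d\pi(G),\qquad z\in\mathcal T_q .
\end{equation}
The sign is that of the permutation which makes the partners adjacent and
preserves their order.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:local} and a diagonal argument, we may assume that all the
functions $W_N$ converge to functions holomorphic near their tubes.

\smallskip\noindent\emph{Step 1: a commutative limit.}
For real $t,t'$, the operators
$N^{-1}\sum_j\chi_a^j(\ii t)\chi_b^j(\ii t')$ are contractions and form a
family closed under adjoints. By exchangeability of the sites, each joint
moment equals, up to $O(N^{-1})$, a value of $W_N$ with a different site for
each pair. The limiting moments define a state on the free $*$-algebra
generated by this family. In its GNS representation the generators are
bounded, and they commute by Lemma~\ref{lem:local}. The spectral theorem
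realizes them as bounded random variables $R_{ab}(t,t')$, with expectation
denoted by $\mathbf E$. Their second moments are smooth in the times, so
Kolmogorov's criterion provides a continuous version of $R(t):=R(t,0)$.

\smallskip\noindent\emph{Step 2: stationarity and the KMS condition.}
Let $\Psi$ be a monomial in these variables. Represent it by a product
$\Psi_N$ of pairs of operators on the sites $2,3,\dots$, and put
\[
 \vartheta(z,z')=\lim\Omega_N\bigl(\chi_a^1(z)\chi_b^1(z')\Psi_N\bigr),
 \qquad(z,z')\in\mathcal T_2 .
\]
Cyclicity of the trace and Lemma~\ref{lem:local} give
\begin{equation}\label{eq:KMS}
 \vartheta(\beta+\ii t,\beta+\ii t')=\vartheta(\ii t,\ii t')
 =\mathbf E[R_{ab}(t,t')\Psi],\qquad
 \vartheta(\beta+\ii t,0)=\mathbf E[R_{ba}(0,t)\Psi].
\end{equation}
By the first identity, $\zeta\mapsto\vartheta(\zeta+\ii t,\zeta+\ii t')$
extends to a bounded periodic entire function, which is constant. Since
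$\Psi$ is arbitrary, $R(t,t')=R(t-t')$ almost surely.

The inequalities $N^{-1}\sum_jX_j^*X_j\ge0$ with
$X_j=\sum_rx_r\chi_{a_r}^j(\ii t_r)$ pass to the GNS representation. Hence
$R$ is almost surely of positive type, and Bochner's theorem gives
$R(t)=\int e^{-\ii tE}d\nu(E)$ with $\nu\ge0$. The bounded holomorphic
function $\vartheta(z,0)$ has as its two boundary values the Fourier
transforms of $\mathbf E[\Psi\,d\nu_{ab}(E)]$ and
$\mathbf E[\Psi\,d\nu_{ba}(-E)]$. Test against Fourier transforms of
functions in $C_c^\infty(\R)$ and shift the contour. As $\Psi$ is arbitrary,
we obtain $d\nu(-E)^\top=e^{-\beta E}d\nu(E)$ almost surely. The
anticommutation relations give $R(0)+R(0)^\top=I$. Therefore
$G(z)=\int e^{-zE}d\nu(E)$ belongs to $\LL$; let $\pi$ be its law.

\smallskip\noindent\emph{Step 3: continuation.}
On $(\ii\R)^q$, formula \eqref{eq:law} follows by reordering the factors
with Lemma~\ref{lem:local}. For $x+\ii y$ in the interior of $\mathcal T_q$,
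evaluate the difference of the two sides at $\zeta x+\ii y$. It is
holomorphic for $0<\re\zeta<1$, continuous on the closed strip, and zero on
$\ii\R$. It thus vanishes identically. Continuity gives \eqref{eq:law} on all
of $\mathcal T_q$.
\end{proof}

We call $\pi$ a \emph{limit law}, and the elements of its support
\emph{phases}. A limit law is determined by the integrals of monomials in
the variables $G_{ab}(\tau)$. By \eqref{eq:law}, inside a time-ordered
expectation one may replace each factor
$N^{-1}\sum_j\chi_a^j(\tau)\chi_b^j(\tau')$ by $G_{ab}(\tau-\tau')$ and
integrate against $\pi$. Coinciding sites account for a fraction $O(N^{-1})$
of the terms. The same rule therefore replaces
\begin{equation}\label{eq:rule}
 N^{-4}\sum_{T,\jj}h_{T,\jj}(\tau)h_{T,\jj}(\tau')
 \quad\text{by}\quad V(G(\tau-\tau')).
\end{equation}

\section{The cavity recursion and the selection of phases}\label{sec:cavity}

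For $G\in\B$ put
$D_n(G)=\omega_nI+\wh{\Sigma(G)}_n-\mu\varepsilon$. On the open set where
$\det D_n(G)>0$ for all $n$, let $\Gamma(G)\in\B$ be the function with
coefficients $D_n(G)^{-1}$, and define
\[
 L(G)=\frac m2\log2+\sum_{n\ge0}\log\det\frac{D_n(G)}{\omega_n},\qquad
 \V(G)=\frac\beta8\int_0^\beta V(G)\,d\tau,\qquad A=L-3\V .
\]
The series converges because the coefficients of $\Sigma(G)$ are square
summable and $\tr\varepsilon=0$. The open set contains $\LL$, where the
symmetric part of $D_n$ is at least $\omega_n$ and
$\|D_n^{-1}\|\le\omega_n^{-1}$. We call $A$ the \emph{action}. The solution
set of the Schwinger--Dyson equation is
\[
 \Sol=\{G\in\LL:G=\Gamma(G)\}.
\]

\begin{lemma}\label{lem:sard}
The maps $\Gamma$ and $A$ are real analytic, the derivative $\Gamma'(G)$ is
compact, and every fixed point of $\Gamma$ is a critical point of $A$. The
set $\Sol$ is compact, as is its union over a compact set of parameters.
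The set $A(\Sol)$ has Lebesgue measure zero.
\end{lemma}
\begin{proof}
The coefficients of $\Gamma(G)-I/2$ are
$D_n^{-1}-\omega_n^{-1}I=O(\omega_n^{-2})$, locally uniformly in $G$ and
uniformly on $\LL$. Neumann series show that $A$ is analytic and that
$\Gamma$ is analytic with values in $H^1(0,\beta)$. The compact embedding of
$H^1$ into the continuous functions gives the compactness assertions.
Homogeneity of $V$ yields $\tr(\delta\Sigma\,G^\top)=\frac34\delta V$.
Hence, by Parseval's identity,
\[
 \delta A=\frac\beta2\int_0^\beta
 \tr\bigl(\delta\Sigma\,(\Gamma(G)-G)^\top\bigr)\,d\tau ,
\]
which vanishes at fixed points. Since $I-\Gamma'(G)$ is Fredholm,
Lyapunov--Schmidt reduction places $\Sol$ locally in a finite-dimensional
smooth submanifold of $\B$. Sard's theorem for the restriction of $A$ to this
submanifold completes the proof.
\end{proof}

We next compare consecutive system sizes, following the cavity scheme of
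Aizenman, Sims and Starr \cite{ASS03}.

\begin{proposition}\label{prop:cavity}
Let $\pi$ be the limit law along a sequence of sizes $N$. Then $\pi(\Sol)=1$
and $\E Z_{N+1}/\E Z_N\to\int e^A\,d\pi$. Along the sizes $N+1$, the limit
law is $e^A\pi/\int e^A\,d\pi$.
\end{proposition}
\begin{proof}
Let $H'$ be the Hamiltonian \eqref{eq:H} on $N$ sites with $\eta_{N+1}$ in
place of $\eta_N$, and let $Z'$ be its partition function. It suffices to
treat further subsequences along which $H'$ has a limit law $\pi'$. In
distribution, $H_N=H'+H''$, where $H''$ is an independent quartic term with
coefficient $(\eta_N^2-\eta_{N+1}^2)^{1/2}$. Labelling the new site by $0$,
we also have
\[
 H_{N+1}=H'+\frac{\ii\mu}2\varepsilon_{ab}\chi_a^0\chi_b^0+H^\circ ,
\]
where $H^\circ$ collects the quadruples containing $0$.

Expand in a Dyson series with respect to $X=H''$ or $X=H^\circ$, and average
over the couplings of $X$. This inserts in the time-ordered trace the
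exponential series of $\frac12\iint\E[X(\tau)X(\tau')]\,d\tau\,d\tau'$. The
variances of the couplings of $X$ have bounded sum. By H\"older's
inequality, the $k$th term is therefore at most $\E Z'\,C^{k+1}/k!$, and we
may pass to the limit term by term. For $H''$, the rule \eqref{eq:rule} and
$N^4(\eta_N^2-\eta_{N+1}^2)\to3/4$ turn the exponent into $3\V(G)$. For
$H^\circ$, the exponent becomes
\[
 \frac12\iint\Sigma(G(\tau-\tau'))_{ab}\,
 \chi_a^0(\tau)\chi_b^0(\tau')\,d\tau\,d\tau' .
\]
The remaining trace over site $0$ is Gaussian. By Wick's theorem it equals
$e^{L(G)}$, and with the insertion $\chi_a^0(\tau)\chi_b^0(0)$ it equals
$e^{L(G)}\Gamma(G)_{ab}(\tau)$. Indeed, with $\lambda\Sigma$ in place of
$\Sigma$ and $\lambda$ small, the closed loops sum to the logarithm of the
determinant ratio and the open chains to $D_n^{-1}$. Both sides of both
identities are entire in $\lambda$.

Let $\Psi$ be a monomial in the variables $G_{ab}(\tau)$, represented by a
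time-ordered product $\Psi_N$ of pairs on the sites $1,2,\dots$. We have
shown that
\begin{align*}
 \frac{\E Z_N}{\E Z'}\,\Omega_N(\Psi_N)&\longrightarrow
   \int\Psi e^{3\V}d\pi',\qquad
 \frac{\E Z_{N+1}}{\E Z'}\,\Omega_{N+1}(\Psi_{N+1})\longrightarrow
   \int\Psi e^{L}d\pi',\\
 \frac{\E Z_{N+1}}{\E Z'}\,
 \Omega_{N+1}\bigl(\TO\,\Psi_{N+1}\chi_a^0(\tau)\chi_b^0(0)\bigr)
 &\longrightarrow\int\Psi\,\Gamma(G)_{ab}(\tau)\,e^{L}d\pi' .
\end{align*}
The first line gives $\pi\propto e^{3\V}\pi'$, the law at size $N+1$, and the
ratio of partition functions. By exchangeability, the last limit also equals
$\int\Psi\,G_{ab}(\tau)e^Ld\pi'$. Thus $G=\Gamma(G)$ almost surely.
\end{proof}

The recursion moves weight toward larger values of the action. The gaps in
$A(\Sol)$ prevent this effect from being undone by a slow drift.

\begin{theorem}[Selection of phases]\label{thm:select}
The limit $p=\lim N^{-1}\log\E Z_N$ exists, and every limit law is carried by
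$\{G\in\Sol:A(G)=p\}$.
\end{theorem}
\begin{proof}
Let $\Psi$ range over the monomials with times in
$\beta\mathbb Q\cap(0,\beta]$. Their integrals define the weak topology on
probability measures on the compact set $\Sol$. Choose such a measure $\pi_N$
whose moments are nearest to $(\Omega_N(\Psi_N))_\Psi$ in a product metric,
assigning the value zero to monomials of degree larger than $N$. By
Propositions~\ref{prop:law} and~\ref{prop:cavity}, $\pi_N\to\pi$ along any
sequence with limit law $\pi$.

Fix $a\notin A(\Sol)$, and let $\delta>0$ be its distance from this set. The
set $\{A>a\}$ is open and closed in $\Sol$. Put $x_N=\pi_N(A>a)$. Applying
Proposition~\ref{prop:cavity} along subsequences gives
\[
 x_{N+1}\ge\Theta(x_N)-o(1),\qquad
 \Theta(x)=\frac{e^{2\delta}x}{e^{2\delta}x+1-x}.
\]
The function $\Theta$ is increasing, and $\Theta(x)-x$ has a positive lower
bound on each interval $[\theta,1-\theta]$, $0<\theta<\frac12$. If
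$x_N\ge\theta$ at a sufficiently large $N$, the sequence therefore reaches
$1-\theta$ and stays above it. Hence $x_N$ tends to $0$ or to $1$.

This limit is nonincreasing in $a$, and the admissible $a$ are dense by
Lemma~\ref{lem:sard}. Let $p$ be the point at which the limit changes from
$1$ to $0$. Every limit law is then carried by $\{A=p\}$. By
Proposition~\ref{prop:cavity}, $\E Z_{N+1}/\E Z_N\to e^p$ along the full
sequence.
\end{proof}

\section{Comparison with a determinant interaction}\label{sec:det}

Throughout this section $\mu=0$.

\subsection{The covariance polynomials}

The Majorana model has the law of \eqref{eq:H} for one symmetric tensor, with
$T_{1111}=T_{2222}=1$, $T_{1122}=\alpha$ and $T_{1112}=T_{1222}=0$. For
Hermitian $G$ with $G_{11}=x$, $G_{22}=y$, $G_{12}=z$,
\begin{equation}\label{eq:VM}
 V=x^4+y^4+2\re z^4+12\alpha(x^2+y^2)\re z^2
 +6\alpha^2\bigl(x^2y^2+4xy|z|^2+|z|^4\bigr).
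\end{equation}
In this case let $\M$ be the space of all Hermitian $2\times2$ matrices.

For the complex model write $c_a=(\chi_{2a-1}+\ii\chi_{2a})/\sqrt2$. Regard
$G$ as a bilinear form on the span of the $\chi_a$, and put
$P_{ab}=G(c_a,c_b^*)$, $M_{ab}=G(c_a^*,c_b)$. For a real tensor
$t_{abcd}=t_{cdab}$, let
$k_\jj=t_{abcd}c_{aj_1}^*c_{bj_2}^*c_{cj_3}c_{dj_4}$. The operators
$(k_\jj+k_\jj^*)/\sqrt2$ and $\ii(k_\jj-k_\jj^*)/\sqrt2$ define an
interaction with two real tensors and covariance
\[
 V=2\,t_{abcd}\,t_{a'b'c'd'}M_{aa'}M_{bb'}P_{cc'}P_{dd'} .
\]
The law of \eqref{eq:HC} is obtained when the nonzero entries are
$t_{1111}=t_{2222}=1$ and $t_{abcd}=2\alpha$ for $a\ne b$, $c\ne d$. In
agreement with \cite[Eq.~(2.8)]{KMTZ20},
\begin{equation}\label{eq:VC}
\begin{split}
 \tfrac12V={}&(P_{11}M_{11})^2+(P_{22}M_{22})^2
 +2\re\bigl(P_{12}^2M_{12}^2\bigr)\\
 &+16\alpha(P_{11}M_{11}+P_{22}M_{22})\re(P_{12}M_{12})\\
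 &+16\alpha^2\bigl(P_{11}P_{22}+|P_{12}|^2\bigr)
 \bigl(M_{11}M_{22}+|M_{12}|^2\bigr).
\end{split}
\end{equation}
Here let $\M$ consist of the Hermitian matrices with $G(c_a,c_b)=0$. A fixed
unitary matrix conjugates them to $P\oplus M$, and transposition acts by
$(P,M)\mapsto(M^\top,P^\top)$.

Let $e$ be the antisymmetric $2\times2$ matrix with $e_{12}=1$. The
\emph{determinant interaction} is obtained by replacing $T$, respectively
$t$, by $2^{-1/2}\J\,e_{ab}e_{cd}$. In both cases its covariance and
self-energy on positive definite $G\in\M$ are
\begin{equation}\label{eq:V0}
 V_0(G)=m\J^2(\det G)^{4/m},\qquad
 \Sigma_0(G)=\J^2(\det G)^{4/m}(G^{-1})^\top .
\end{equation}
Both $V$ and $V_0$ depend only on the orthogonal projection of $G$ onto $\M$.
Their self-energies therefore take values in $\M$. Since $\M+\ii\M$ is an
algebra, solutions of the Schwinger--Dyson equation take values in $\M$ as
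well. Formulas \eqref{eq:VM}--\eqref{eq:V0} give
\begin{equation}\label{eq:iso}
 V(I)=V_0(I)=m\J^2,\qquad\Sigma(I)=\Sigma_0(I)=\J^2I .
\end{equation}

The next inequality is an instance of the Kempf--Ness minimum principle
\cite{KN79}.

\begin{lemma}\label{lem:KN}
For positive definite $G\in\M$ one has $V(G)\ge V_0(G)$. If equality holds,
then $\Sigma(G)=\Sigma_0(G)$.
\end{lemma}
\begin{proof}
Write $G=e^X$. Then $G^{\otimes4}=e^{X_1+\dots+X_4}$, where $X_r$ acts as $X$
on the $r$th factor. Apply Jensen's inequality to the spectral measure of
this sum in the vector $\bigoplus T$. By \eqref{eq:iso},
\[
 V(G)\ge V(I)\exp\frac{V'(I)X}{V(I)}=m\J^2e^{4\tr X/m}=V_0(G).
\]
A point of equality is an interior minimum of $V-V_0$, so the gradients
agree there.
\end{proof}

\subsection{Rigidity of the symmetric solution}

Let $w=\int e^{-\tau E}d\nu$ be a scalar Lehmann function. For
$\lambda\in2\pi\mathbb Z/\beta$, the numbers
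\begin{equation}\label{eq:boson}
 \widetilde w(\lambda):=\int_0^\beta w\cos(\lambda\tau)\,d\tau
 =\int\frac{E(1-e^{-\beta E})}{E^2+\lambda^2}\,d\nu(E)
\end{equation}
are nonnegative and nonincreasing in $|\lambda|$; the integrand is read as
$\beta$ at $E=\lambda=0$. This gives a cancellation between interaction and
self-energy of the kind that obstructs odd-frequency pairing in Eliashberg
theory \cite{LHSB22}.

\begin{lemma}\label{lem:schur}
Let $w$ and $\gamma\ne0$ be scalar Lehmann functions. For every real
continuous $u$ even about $\beta/2$,
\[
 \frac\beta2\int_0^\beta wu^2\,d\tau\le
 \sum_{n\ge0}\frac{\wh{(w\gamma)}_n}{\wh\gamma_n}\,\wh u_n^{\,2}.
\]
\end{lemma}
\begin{proof}
In the sine basis, multiplication by $w$ has the symmetric matrix
\[
 w_{nl}=\beta^{-1}\bigl(\widetilde w(\omega_n-\omega_l)
 -\widetilde w(\omega_n+\omega_l)\bigr)\ge0 .
\]
Multiply the inequality
$2\wh u_n\wh u_l\le\wh u_n^{\,2}\wh\gamma_l/\wh\gamma_n
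+\wh u_l^{\,2}\wh\gamma_n/\wh\gamma_l$ by $w_{nl}$ and sum.
\end{proof}

\begin{lemma}\label{lem:imag}
For any interaction, let $G\in\Sol$ satisfy
$\frac d{dt}\big|_{t=1}V(\re G+\ii t\im G)\le0$ on $[0,\beta]$. Then
$\im G=0$.
\end{lemma}
\begin{proof}
Write $D_n=S_n+B_n$ with $S_n>0$ symmetric and $B_n=\wh{(\im\Sigma)}_n$
antisymmetric. If $\ii\lambda_r$ are the eigenvalues of
$S_n^{-1/2}B_nS_n^{-1/2}$, then
$\tr(B_nD_n^{-1})=\sum_r\lambda_r^2/(1+\lambda_r^2)$. On the other hand,
\[
 \sum_n\tr(B_n\wh G_n)=\frac\beta2\int_0^\beta\tr(\im\Sigma\,\im G)\,d\tau
 =\frac\beta8\int_0^\beta\frac d{dt}\Big|_{t=1}V(\re G+\ii t\im G)\,d\tau
 \le0 .
\]
Thus every $B_n$ vanishes, and every $\wh G_n$ is symmetric.
\end{proof}

We call a solution \emph{diagonal} if $G_{12}\equiv0$ in the Majorana model,
and if $P_{12}\equiv0$ in the complex model. In the latter case also
$M_{12}\equiv0$, since $M(\tau)=P(\beta-\tau)^\top$.

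\begin{proposition}\label{prop:rigid}
Equation \eqref{eq:scalar} has exactly one solution $g$. For the determinant
interaction, $\Sol=\{gI\}$. For the models \eqref{eq:HM} and \eqref{eq:HC},
the only diagonal element of $\Sol$ is $gI$.
\end{proposition}
\begin{proof}
\emph{Step 1: the solutions are real.}
The function $t\mapsto\det(\re G+\ii t\im G)$ is even and log-concave on
$[-1,1]$. Hence Lemma~\ref{lem:imag} applies to $V_0$. A diagonal solution of
the Majorana model is real by definition. For a diagonal solution of the
complex model, scaling the imaginary part by $t$ replaces $P_{aa}M_{aa}$ by
$\frac14\bigl((P_{aa}+M_{aa})^2-t^2(P_{aa}-M_{aa})^2\bigr)$, for $a=1,2$.
By \eqref{eq:VC}, $V$ increases with these two products, so the lemma applies
again.

\smallskip\noindent\emph{Step 2: the solutions are scalar.}
A real element of $\M$ has the form $\gamma I+F$, with $\tr F=0$ and
$F^2=|F|^2I$. Here the inner product is $F\cdot F'=m^{-1}\tr FF'$. For a real
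solution write $G=\gamma I+F$ and $\Sigma=\sigma I+\Phi$. The inverse of
$\wh\gamma_nI+\wh F_n$ is a multiple of $\wh\gamma_nI-\wh F_n$. Therefore
\begin{equation}\label{eq:traceless}
 \wh\Phi_n=-\frac{\omega_n+\wh\sigma_n}{\wh\gamma_n}\,\wh F_n,\qquad
 \sum_n\frac{\omega_n+\wh\sigma_n}{\wh\gamma_n}|\wh F_n|^2
 +\frac\beta2\int_0^\beta F\cdot\Phi\,d\tau=0 .
\end{equation}

For $V_0$ we have $\sigma=w\gamma$ and $\Phi=-wF$, where
$w=\J^2(\gamma^2-|F|^2)$. The function $w$ is Lehmann, since
$2(\gamma^2-|F|^2)$ equals $\langle e,(G\otimes G)e\rangle$, respectively
$\langle e,(P\otimes P)e\rangle$. Lemma~\ref{lem:schur} and
\eqref{eq:traceless} give $\sum_n\omega_n|\wh F_n|^2/\wh\gamma_n\le0$, so
$F=0$.

For a real diagonal solution of either coupled model,
\[
 \sigma=\J^2(\gamma^2+\lambda|F|^2)\gamma,\qquad
 \Phi=\J^2(|F|^2+\lambda\gamma^2)F,\qquad\lambda=4\J^{-2}-1>-1 .
\]
If $\lambda\ge0$, then \eqref{eq:traceless} immediately gives $F=0$. If
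$\lambda<0$, then
$\gamma^2+\lambda|F|^2=(1+\lambda)\gamma^2-\lambda(\gamma^2-|F|^2)$ is
Lehmann. Lemma~\ref{lem:schur} now yields
\[
 \sum_n\frac{\omega_n}{\wh\gamma_n}|\wh F_n|^2
 +\frac{\beta\J^2}2(1+\lambda)\int_0^\beta|F|^2(\gamma^2+|F|^2)\,d\tau\le0,
\]
and again $F=0$.

\smallskip\noindent\emph{Step 3: the scalar equation.}
By \eqref{eq:iso}, the scalar solutions are exactly the solutions of
\eqref{eq:scalar}. One exists, because Proposition~\ref{prop:cavity} shows
that $\Sol\ne\emptyset$ for $V_0$. Two solutions $g,\gamma$ satisfy
\[
 0\le\frac{\beta\J^2}2\int_0^\beta(g-\gamma)(g^3-\gamma^3)\,d\tau
 =-\sum_n\frac{(\wh g_n-\wh\gamma_n)^2}{\wh g_n\wh\gamma_n},
\]
so they coincide.
\end{proof}

\section{Eigenvalue crossing and logarithmic growth}\label{sec:crossing}

For $0\le s\le1$, join the tensors of the coupled model, multiplied by
$\sqrt s$, to those of the determinant interaction, multiplied by
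$\sqrt{1-s}$. The covariance is $V_s=sV+(1-s)V_0$. We write
$\Gamma_{s,\mu}$, $A_{s,\mu}$ and $\Sol_{s,\mu}$ for the associated objects.
By \eqref{eq:iso}, $gI\in\Sol_{s,0}$ and $A_{s,0}(gI)=\psym$ for every $s$.

\subsection{The response next to the first crossing}

Write elements of $\M$ as $X+\ii Y$, with $X$ real symmetric and $Y$ real
antisymmetric. Since $V_s(G^\top)=V_s(G)$, the Hessian at $I$ does not couple
$X$ and $Y$. Thus there are symmetric operators $\Lambda_s^\pm$ with
\begin{align*}
 V_s''(I)[X+\ii Y]^2&=4\J^2\bigl(\tr(X^\top\Lambda_s^+X)
   +\tr(Y^\top\Lambda_s^-Y)\bigr),\\
 \Sigma_s'(gI)(X+\ii Y)&=\J^2g^2(\Lambda_s^+X-\ii\Lambda_s^-Y).
\end{align*}
Formula \eqref{eq:V0} gives $\Lambda_0^+X=\frac4m(\tr X)I-X$ and
$\Lambda_0^-=-1$. Since $V-V_0$ has a minimum at $I$,
\begin{equation}\label{eq:Lambda}
 \Lambda_s^+\ge-1,\qquad\Lambda_s^-=s\Lambda_1^--(1-s).
\end{equation}
Take $z=\ii d$ in \eqref{eq:VM}, or $P_{12}=-M_{12}=d$ in \eqref{eq:VC}, with
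$d$ real and unit diagonal entries. In both cases $G=I+\ii Y$ and
$V(G)=m\J^2+2\kappa\J^2\tr(Y^\top Y)+O(d^4)$. The largest eigenvalue of
$\Lambda_1^-$ is therefore at least $\kappa$. From now on, the source matrix
$\varepsilon$ in \eqref{eq:H} is an eigenvector for this eigenvalue,
normalized by $\tr(\varepsilon^\top\varepsilon)=1$.

\begin{proposition}\label{prop:cross}
Suppose $\kappa\|K_\beta\|>1$. There are $s\in(0,1)$ and an open neighborhood
$\mathcal N$ of $gI$ in $\B$ such that, for all sufficiently small
$\mu\ne0$, every fixed point $G\in\mathcal N$ of $\Gamma_{s,\mu}$ satisfies
$A_{s,\mu}(G)<\psym$.
\end{proposition}
\begin{proof}
The linearization of $G=\Gamma_{s,\mu}(G)$ at $(gI,0)$ is
\[
 \wh{\delta G}_n=-\wh g_n^{\,2}
 \bigl(\wh{\delta\Sigma}_n-\delta\mu\,\varepsilon\bigr).
\]
Its solutions take values in $\M$. Decompose them along orthonormal
eigenvectors of $\Lambda_s^\pm$. A component $u$ belonging to an eigenvalue
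$\lambda\ge-1$ of $\Lambda_s^+$ satisfies
$\wh u_n/\wh g_n^{\,2}=-\lambda\J^2\wh{(g^2u)}_n$. By Lemma~\ref{lem:schur}
and \eqref{eq:scalar},
\begin{equation}\label{eq:nondeg}
 \sum_n\frac{\wh u_n^{\,2}}{\wh g_n^{\,2}}
 \le\frac{\beta\J^2}2\int_0^\beta g^2u^2\,d\tau
 \le\sum_n\Bigl(\frac1{\wh g_n^{\,2}}-\frac{\omega_n}{\wh g_n}\Bigr)
 \wh u_n^{\,2},
\end{equation}
so $u=0$. For a component belonging to an eigenvalue $\lambda$ of
$\Lambda_s^-$, put $\wh u_n=\wh g_ny_n$. Then $y\in\ell^2$, and
$(1-\lambda K_\beta)y$ equals $\delta\mu\,\wh g$ along $\varepsilon$ and zero
along the other eigenvectors.

The operator $K_\beta$ is nonnegative, and it is compact because
$\wh g_n\to0$. Its entries are nonnegative by \eqref{eq:boson}. Its top
eigenspace therefore contains a nonzero vector with nonnegative entries.
Such a vector is not orthogonal to $\wh g$, whence
\begin{equation}\label{eq:pole}
 \bigl\langle\wh g,(1-\lambda K_\beta)^{-1}\wh g\bigr\rangle
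 \longrightarrow-\infty\qquad\text{as }\lambda\downarrow\|K_\beta\|^{-1}.
\end{equation}
By \eqref{eq:Lambda} and the hypothesis, the largest eigenvalue $\lambda(s)$
of $\Lambda_s^-$ increases through $\|K_\beta\|^{-1}$ at some $s_*\in(0,1)$.
Choose $s$ slightly larger than $s_*$. Then $1-\lambda(s)K_\beta$ is
invertible, the expression in \eqref{eq:pole} is negative at $\lambda(s)$,
and all smaller eigenvalues of $\Lambda_s^-$ lie below $\|K_\beta\|^{-1}$.

Consequently $I-\Gamma_{s,0}'(gI)$ is injective, and it is invertible by
Lemma~\ref{lem:sard}. The implicit function theorem gives a locally unique
analytic branch of fixed points $G_\mu$. Since they are critical points of
the action,
\[
 \frac d{d\mu}A_{s,\mu}(G_\mu)
 =\sum_n\tr\bigl(\varepsilon^\top\wh{(G_\mu)}_n\bigr).
\]
This vanishes at $\mu=0$, and its derivative there is
$\langle\wh g,(1-\lambda(s)K_\beta)^{-1}\wh g\rangle<0$.
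\end{proof}

\subsection{Growth of the ladder operator}

\begin{proof}[Proof of Theorem~C(ii)]
Rescaling time leaves $K_\beta$ unchanged and reduces the problem to $\J=1$.
All constants below are absolute. For $0\le\tau\le\beta/2$, the kernel in
\eqref{eq:scalar} is nonincreasing in $\tau$ and lies between
$\frac14e^{-|E|\tau}$ and $e^{-|E|\tau}$. Its sine coefficient is
$\omega_n/(\omega_n^2+E^2)$, which is comparable to
$\omega_n\int_0^{1/\omega_n}\tau e^{-|E|\tau}d\tau$. Every scalar Lehmann
function $u$ therefore satisfies
\begin{equation}\label{eq:tauber}
 \wh u_n\asymp\omega_n\int_0^{1/\omega_n}\tau\,u(\tau)\,d\tau .
\end{equation}

\smallskip\noindent\emph{Step 1: two-sided bounds.}
By \eqref{eq:scalar}, \eqref{eq:tauber} and monotonicity,
$1\ge\wh g_n\wh{(g^3)}_n\ge c\,\omega_n^{-2}g(1/\omega_n)^4$. Consecutive
frequencies have ratio at most three, so $g(\tau)\le C\tau^{-1/2}$ on
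$(0,\beta/2]$. Inserting this in \eqref{eq:tauber} gives
$\wh{(g^3)}_n\le C\omega_n^{1/2}$, and hence
\begin{equation}\label{eq:lowfreq}
 \wh g_n\ge c\,\omega_n^{-1/2}\qquad\text{for }\omega_n\le1 .
\end{equation}
For $t=1/\omega_n\ge1$, it follows that
$\int_0^t\tau g\,d\tau\ge ct^{3/2}$. For a small absolute $\theta>0$, the
upper bound on $g$ shows that $[0,\theta t]$ contributes at most
$\frac12ct^{3/2}$. The remaining part is at most $t^2g(\theta t)$. Thus
$g(\theta t)\ge\frac12ct^{-1/2}$, and monotonicity gives
\begin{equation}\label{eq:longtime}
 g(\tau)\ge c\,\tau^{-1/2}\qquad\text{for }1\le\tau\le\theta\beta/\pi .
\end{equation}

\smallskip\noindent\emph{Step 2: a test vector.}
Let $\beta$ be large. Put $y_n=\wh g_n$ for $\omega_n\le\beta^{-1/2}$ and
$y_n=0$ otherwise. By \eqref{eq:lowfreq}, $\|y\|^2\ge c\beta\log\beta$. For
$0\le\tau\le\sqrt\beta$ we have
$\sum_n\wh g_ny_n\cos(\omega_n\tau)\ge\frac12\|y\|^2$. Therefore
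\eqref{eq:K} and \eqref{eq:longtime} give
\[
 \frac{\langle y,K_\beta y\rangle}{\|y\|^2}
 \ge\frac{\|y\|^2}{2\beta}\int_1^{\sqrt\beta}g^2\,d\tau
 \ge c\log^2\beta .\qedhere
\]
\end{proof}

\section{Long-range order and the phase transition}\label{sec:proofs}

\begin{proof}[Proof of Theorem~C(i)]
Let $p(u,v,\mu)$ be the pressure given by Theorem~\ref{thm:select} when the
tensors of the coupled model are multiplied by $u$ and those of the
determinant interaction by $v$. Thus $V_s$ corresponds to
$(u,v)=(\sqrt s,\sqrt{1-s})$. Write $\V$ and $\V_0$ for the functionals
associated with $V$ and $V_0$.

\smallskip\noindent\emph{Step 1: convexity and monotonicity.}
The Hamiltonian is linear in $(u,v,\mu)$. Hence $\log\E Z_N$ is convex, and
$p$ is convex and locally Lipschitz. The antilinear automorphism fixing every
$\chi_a^j$ reverses only the sign of $\mu$. So $p$ is even in $\mu$, and
\begin{equation}\label{eq:even}
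 p(u,v,\mu)\ge p(u,v,0).
\end{equation}
Let $\pi$ be a limit law at $(u,v,\mu)$. By Gaussian integration by parts and
\eqref{eq:rule}, the $(u,v)$-gradient of $N^{-1}\log\E Z_N$ converges along
the corresponding sequence to
\begin{equation}\label{eq:subgrad}
 \Bigl(2u\int\V\,d\pi,\ 2v\int\V_0\,d\pi\Bigr).
\end{equation}
This vector is therefore a subgradient of $p(\cdot,\cdot,\mu)$. On the arc
$(u,v)=(\sin\phi,\cos\phi)$, $0\le\phi\le\pi/2$, its tangential component is
$2uv\int(\V-\V_0)\,d\pi$, which is nonnegative by Lemma~\ref{lem:KN}. Wherever
the restriction of $p$ to the arc is differentiable, its derivative equals
the tangential component of every subgradient. Thus $p$ is nondecreasing
along the arc. By Proposition~\ref{prop:rigid} and
Theorem~\ref{thm:select}, $p(0,1,0)=\psym$.

\smallskip\noindent\emph{Step 2: strict inequality.}
Suppose that $p(1,0,0)=\psym$. Then $p(\cdot,\cdot,0)$ is constant on the
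arc. Take $s$ and $\mathcal N$ from Proposition~\ref{prop:cross}, and fix the
corresponding $(u,v)$. Choose limit laws $\pi_\mu$ for a sequence
$\mu\downarrow0$. By Lemma~\ref{lem:sard}, a subsequence converges weakly to
a probability measure $\pi_0$ on $\Sol_{s,0}$. The subgradient inequality
passes to the limit, so \eqref{eq:subgrad} with $\pi=\pi_0$ is a subgradient
at $\mu=0$. Its tangential component must vanish.

By Lemma~\ref{lem:KN}, $\pi_0$-almost every $G$ then satisfies $V(G)=V_0(G)$
and $\Sigma(G)=\Sigma_0(G)$ on $[0,\beta]$. Such a $G$ solves the equation of
the determinant interaction, so $G=gI$ by Proposition~\ref{prop:rigid}. It
follows that $\pi_\mu(\mathcal N)>0$ for small $\mu$ in the subsequence.
Theorem~\ref{thm:select} and Proposition~\ref{prop:cross} now give
\[
 p(u,v,\mu)<\psym=p(u,v,0),
\]
contradicting \eqref{eq:even}. Hence $p(1,0,0)>\psym$. By
Lemma~\ref{lem:conc}, this annealed pressure is $p(\beta)$.

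\smallskip\noindent\emph{Step 3: long-range order.}
Choose a sequence of sizes realizing the lower limit in \eqref{eq:LRO} and
having a limit law $\pi$. Every phase $G$ has action $p(\beta)>\psym$. By
Proposition~\ref{prop:rigid}, it is not diagonal. Let $o_G$ denote $G_{12}$
in the Majorana model and $P_{12}$ in the complex model. This function is
continuous on $0\le\re z\le\beta$, holomorphic in the interior, and not
identically zero. By Schwarz reflection it cannot vanish identically on the
boundary segment $[0,\ii t_0]$. Lemma~\ref{lem:conc},
Proposition~\ref{prop:law} and dominated convergence give
\[
 \int_0^{t_0}\E\bigl\langle O_N(t)^*O_N(t)\bigr\rangle\,dt
 \longrightarrow\int\!\!\int_0^{t_0}|o_G(\ii t)|^2\,dt\,d\pi(G)>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~A and~B]
Convergence of the pressure follows from Lemma~\ref{lem:conc} and
Theorem~\ref{thm:select}. In both models $\kappa\le3$. For a sufficiently
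large absolute $C_0$, Theorem~C(ii) therefore gives
$\kappa\|K_\beta\|\ge cC_0^2>1$ whenever $\beta\ge\beta_0$. Theorem~A and
Theorem~B(ii) now follow from Theorem~C(i).

For $G,G'\in\LL$, the resolvent identity gives
\[
 \|\Gamma(G)-\Gamma(G')\|_\infty
 \le C\sum_n\omega_n^{-2}\,\|G-G'\|_\infty\le C\beta^2\|G-G'\|_\infty ,
\]
with $C$ depending only on $\alpha$. For small $\beta$ we obtain
$\Sol=\{gI\}$. The only limit law is then the point mass at $gI$, which
proves Theorem~B(i).

Finally, rescale \eqref{eq:scalar} to the unit interval, where it depends
analytically on the coupling $\beta\J$. Its solution is continuous in this
parameter, by compactness and uniqueness. It is nondegenerate by
\eqref{eq:nondeg}. The implicit function theorem shows that $\psym$ is real
analytic on $(0,\infty)$. Since $p-\psym$ vanishes for small $\beta$ and is
positive for large $\beta$, the function $p$ is not real analytic.
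\end{proof}

\begin{remark}[The antiunitary symmetry]\label{rem:anti}
Let $\alpha>1$. On real positive definite matrices, \eqref{eq:VM} and
\eqref{eq:VC} increase with the squared modulus of the off-diagonal entry.
The off-diagonal part of $\Phi$ is then a nonnegative multiple of that of
$F$. Pairing the first identity in \eqref{eq:traceless} with this part shows
that every real solution is diagonal. Hence every phase has $\im G\not\equiv0$
when $\kappa\|K_\beta\|>1$. For the Majorana model, the real change of flavors
$(\chi_1\pm\chi_2)/\sqrt2$ replaces $\alpha$ by $(1-\alpha)/(1+3\alpha)$, up
to a rescaling of the Hamiltonian \cite[Section~2.1]{KKTZ19}. The same
conclusion thus holds for $-\frac13<\alpha<0$. The antiunitary particle--hole
symmetry of \eqref{eq:HM} acts by $G\mapsto\overline G$, so it is broken as
well in these two ranges.
\end{remark}

\appendix
\section{Analyticity and asymptotic anticommutation}\label{app:local}

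The proof counts nested commutators. A moment bound of the same kind for one
SYK model appears in \cite[Lemma~C.3]{AACH26}.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
\emph{Step 1: derivative bounds.}
Fix $z\in\mathcal T_q$ and put
$\ell=|\beta-z_1+z_q|+\sum_{r<q}|z_r-z_{r+1}|$. A derivative of total order
$n$ replaces the Majorana operators by iterated commutators with $H_N$, with
$n$ commutators altogether. Expand each of them using \eqref{eq:H}. List the
commutators factor by factor, starting from the innermost in each factor.

A commutator with the source does not enlarge the set of sites supporting an
operator. That set has at most $1+3n$ elements, so such a commutator
increases the norm by a factor at most $Cn$. A commutator with $h_{T,\jj}$
increases the norm by a factor at most $C$. It vanishes unless $\jj$ meets
the \emph{used sites}, namely $j_1,\dots,j_q$ and the sites of the earlier
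quadruples.

Consider a term with $k\le n$ quadruples. It has the form
$\eta_N^k\,\E[\xi_1\cdots\xi_k\,U(\xi)]/\E Z_N$. Here $U$ is a trace of
deterministic operators separated by factors $e^{-\zeta H_N}$, whose
exponents satisfy $\re\zeta\ge0$ and $\sum\zeta=\beta$. Gaussian integration
by parts expresses the expectation as a sum over partitions of
$\{1,\dots,k\}$ into pairs and singletons. A pair forces its two indices to
coincide, and a singleton differentiates $U$. By Duhamel's formula and
H\"older's inequality, a derivative of $U$ of order $d$ is bounded by
$(C\eta_N\ell)^dZ_N$ times the product of the operator norms.

Each block of the partition thus carries a factor $\eta_N^2$. At its first
occurrence, its quadruple must meet the used sites, which leaves at most
$C(q+n)N^3$ choices. Summing over these choices costs at most $C_\ell(q+n)$
per block. There are at most $k^{2b}/b!$ partitions with $b$ pairs, and each
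has $k-b$ blocks. Taking $C_\ell\ge1$, their total contribution is at most
\[
 \sum_b\frac{k^{2b}}{b!}\bigl(C_\ell(q+n)\bigr)^{k-b}
 \le e^n\bigl(C_\ell(q+n)\bigr)^k .
\]
Include the operator norms and the at most $2^n$ choices of positions for the
source commutators. Every derivative of order $n$ at $z$ is then bounded by
$(C_\ell'(q+n))^n\le e^{q}(eC_\ell')^n\,n!$. Hence the Taylor series at $z$
is bounded uniformly in $N$ on a polydisc independent of $N$. This proves
the first assertion.

\smallskip\noindent\emph{Step 2: anticommutation.}
Apply the same expansion to a fixed Taylor coefficient of
$W_N+\widetilde W_N$ at $z=0$. Each term contains the anticommutator of two
odd operators, grown from the sites $j_r$ and $j_{r+1}$. View the quadruples
as edges of a hypergraph on the sites. Each of these two operators is
supported in the connected component of its initial site.

Suppose that every block, at its first occurrence, meets the used sites in
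exactly one site. Adding its edge then never joins two components containing
initial sites. The two supports are disjoint, and the anticommutator
vanishes. In every nonzero term, some block must therefore meet the used
sites at least twice. For this block there are $O(N^2)$ choices instead of
$O(N^3)$. Each fixed Taylor coefficient is thus $O(N^{-1})$.

By Step~1, the functions $W_N+\widetilde W_N$ form a normal family on a
connected neighborhood of $(\ii\R)^q$. Every limit has zero Taylor series at
the origin and so vanishes identically.
\end{proof}

\end{document}
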